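\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\tE{\widetilde{\mathbb{E}}}
\def\OO{\mathbb{O}}
\def\SO{\mathbb{SO}}
\def\A{\mathbf{A}}
\def\B{\mathbf{B}}
\def\D{\mathbf{D}}
\def\G{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\M{\mathbf{M}}
\def\bO{\mathbf{O}}
\def\U{\mathbf{U}}
\def\V{\mathbf{V}}
\def\W{\mathbf{W}}
\def\X{\mathbf{X}}
\def\Y{\mathbf{Y}}
\def\Z{\mathbf{Z}}
\def\x{\mathbf{x}}
\def\y{\mathbf{y}}
\def\p{\mathbf{p}}
\def\v{\mathbf{v}}
\def\bLambda{\boldsymbol{\Lambda}}
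\def\bXi{\boldsymbol{\Xi}}
\def\bGamma{\boldsymbol{\Gamma}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\eps{\varepsilon}
\def\op{\mathrm{op}}
\def\BL{d_{\mathrm{BL}}}
\def\emp{\operatorname{emp}}
\def\diag{\operatorname{diag}}
\def\dist{\operatorname{dist}}
\def\Haar{\operatorname{Haar}}
\def\GOE{\operatorname{GOE}}

\title[Universality for iterated Hadamard and Fourier matrices]{Universality of free energies and ground states for iterated Hadamard and Fourier matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Randomized Hadamard and Fourier transforms serve as fast substitutes for Gaussian and Haar-distributed matrices. Approximate Message Passing algorithms have the same dynamics on both kinds of matrices. Quantities that involve all vectors at once, such as the ground state of a spin glass or a restricted isometry constant, are not determined by these dynamics, and for a single transform they are in general not universal.

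We show that they become universal when the transform is iterated. Let $\bO$ be a product of $k$ flat $n\times n$ orthogonal matrices interleaved with random signs, where $k/\log^* n\to\infty$. Then every normalized maximum and every free energy of a Lipschitz function of $\bO\x$, over an arbitrary bounded set of vectors $\x$, agrees asymptotically with its value for a Haar matrix. No convexity, separability, or restriction on the temperature is needed, and no bounded $k$ suffices. In particular, there are matrices that can be applied with a slowly growing number of fast transforms and that have the Parisi free energy or, in the proportional regime, the Gaussian restricted isometry constants and the Gaussian threshold for uniform $\ell_1$ recovery.

The proof does not compute any of these limits. We show that all vectors look Gaussian at most intermediate layers of the product. At such a layer, invariance under a sign flip implies the Ward identity of the full rotation group, which allows an interpolation to Haar measure by Brownian motion.
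\end{abstract}

\maketitle

\section{Introduction}

Much of the exact asymptotic theory of high-dimensional inference and of mean-field spin glasses is formulated for Gaussian or rotationally invariant matrices. Such a matrix takes order $n^2$ operations to store and to apply. In computations it is often replaced by a product of Hadamard or Fourier transforms and random diagonal signs, for example in dimension reduction \cite{AC09}, nearest neighbor search \cite{AILRS15}, and kernel approximation \cite{YSCHK16}. Experiments in compressed sensing support substitutions of this kind with remarkable precision \cite{DT09,MJGD13}. It is natural to ask how much of the Gaussian theory survives them.

For matrices with independent entries, universality is understood at two levels. At the algorithmic level, it concerns the iterates of Approximate Message Passing (AMP) and other first-order methods \cite{BLM15,CL21,Han25}. At the variational level, it concerns free energies and optimal values, whether or not an efficient algorithm can attain them \cite{CH06,KM11,OT18,MS22}. For structured matrices, the algorithmic level was reached by Wang, Zhong, and Fan \cite{WZF24} and by Dudeja, Lu, and Sen \cite{DLS23}, and was extended to deterministic matrices in \cite{GJKP26}. Variational results have mainly been obtained by exhibiting an algorithm that finds the optimizer, as for strongly convex regression in \cite{DSL24}.

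For a single transform, the gap between the two levels is real. Let $\bH$ be the normalized Walsh--Hadamard matrix, and let $\W=\bH\bLambda\bH^\top$ with random signed permutations inserted on both sides of $\bH$. If $\bLambda$ follows the semicircle law, then AMP on $\W$ has the same state evolution as on the GOE \cite{WZF24}. But the eigenvectors of $\W$ are Boolean, so
\[\max_{\x\in\{\pm1\}^n}\frac{1}{2n}\,\x^\top\W\x\to 1,\]
whereas the limit for the GOE is the Parisi constant $0.763\ldots$. Exceptional ground states of this kind were found in deterministic spin models by Marinari, Parisi, and Ritort \cite{MPR94}. Likewise, for each fixed $d$, a random half of the rows of $\bH$ misses some $d$-dimensional affine subspace of frequencies with high probability. Its kernel then contains a vector with $n/2^d$ non-zero entries. So uniform sparse recovery fails at every linear sparsity, although recovery on a random support is possible \cite{CZJDL26}.

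Guarantees that hold uniformly over all vectors do exist for fast transforms. They include restricted isometry bounds \cite{RV08,Bou14,HR17,AR14,JPSSS22} and embeddings of general sets \cite{ORS18}. These determine the required number of rows up to logarithmic or constant factors, and do not give the Gaussian constants.

\subsection{Contributions}

Our goal is to establish variational universality for fast structured matrices. We consider
\[\bO=\bH_k\D_k\cdots\bH_2\D_2\bH_1\D_1,\]
where the $\bH_j$ are flat orthogonal matrices and the $\D_j$ are independent random sign matrices. Our contributions are as follows:
\begin{enumerate}
\item If $k/\log^*n\to\infty$, then $\bO$ and a Haar matrix give asymptotically the same maximum and the same free energy in every Lipschitz variational problem (Theorem \ref{thm:main}). The configuration space, the reference measure, and the objective are otherwise arbitrary. This includes non-convex problems with replica symmetry breaking, and problems for which the Haar value is not even known to converge. The statement is false for every bounded $k$ (Proposition \ref{prop:necessary}).
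\item The same conclusion holds for symmetric and rectangular matrices built from $\bO$, in comparison with orthogonally invariant ensembles, the GOE, and i.i.d.\ Gaussian matrices (Theorems \ref{thm:sym} and \ref{thm:rect}). We deduce the Parisi formula at all temperatures, the Gaussian restricted isometry constants, Gordon's bound with its sharp constant, and the Gaussian strong threshold of basis pursuit. The matrices require $O(kn\log n)$ operations and $O(kn)$ random bits. To our knowledge, these conclusions are new for such transforms.
\item We prove an uncertainty principle at linear sparsity for products of depth $O(\log^*n)$, with no logarithmic loss (Lemma \ref{lem:uncertainty}). It implies that every vector, including one chosen with knowledge of all the signs, has nearly Gaussian empirical distribution after most layers (Lemma \ref{lem:gaussian}).
\item We show that this Gaussianity upgrades invariance under one sign flip to an approximate invariance of all Gibbs measures under infinitesimal rotations (Lemma \ref{lem:ward}). This takes the place of the Lindeberg exchange of independent entries.
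\end{enumerate}

Several ingredients have earlier sources. Repeated products of Hadamard and sign matrices were analyzed by Ailon and Rauhut \cite{AR14}, who obtained restricted isometries of optimal order for sparsity up to about $\sqrt n$. Our uncertainty principle uses Maurey's empirical method, applied separately at each magnitude of the coefficients as in \cite{RV08,Bou14,HR17}. Uniform laws of large numbers for stacks of randomized Hadamard transforms appear in \cite{CN22}. Interpolation by Brownian motion on the group is the liberation process of \cite{Voi99}, and the use of an invariance in law to constrain a Gibbs measure is in the spirit of stochastic stability \cite{AC98}.

\subsection{Notation}
Entries are written $x[i]$ and $M[i,j]$, and $\odot$ is the entrywise product. For matrices of equal size, $\X\cdot\Y=\operatorname{Tr}\X^\top\Y$ and $\|\X\|^2=\X\cdot\X$. The operator norm is $\|\cdot\|_\op$. A vector is $s$-sparse if it has at most $s$ non-zero entries. A random sign matrix is diagonal with i.i.d.\ uniform $\pm1$ entries. We write $\log^*n$ for the number of times the logarithm must be applied to $n$ to reach a value at most 1.

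For $\bXi\in\R^{n\times p}$, $\emp(\bXi)$ is the empirical distribution of its rows. The distance $\BL\le2$ between two laws is the largest difference of expectations of a function that is 1-Lipschitz and bounded by 1. Angle brackets $\langle\cdot\rangle$ denote Gibbs averages. Constants $C,c>0$ do not depend on $n$ and may change from line to line.

\section{Main results}

\subsection{Universality for orthogonal and symmetric matrices}

Fix a constant $K\geq1$ and a sequence $\kappa_n\to0$.

\begin{definition}\label{def:flat}
A matrix $\bH\in\OO(n)$ is \emph{flat} if
\[\max_{i,j}|H[i,j]|\le K/\sqrt n\qquad\text{and}\qquad\|\bH\odot\bH-n^{-1}\mathbf 1\mathbf 1^\top\|_\op\le\kappa_n.\]
An \emph{iterated flat transform of depth $k$} is a product $\bO=\bH_k\D_k\cdots\bH_1\D_1$, where $\bH_1,\ldots,\bH_k$ are deterministic flat matrices and $\D_1,\ldots,\D_k$ are independent random sign matrices.
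\end{definition}

Normalized Hadamard matrices are flat with $K=1$ and $\kappa_n=0$. The discrete cosine and Hartley transforms, which exist for every $n$, are flat with $K=\sqrt2$ and $\kappa_n=O(n^{-1/2})$. Our estimates depend on the $\bH_j$ only through $K$ and $\kappa_n$. By conditioning, each $\D_j$ may therefore be replaced by a uniformly random signed permutation, as in \cite{WZF24}.

\begin{definition}\label{def:problem}
A \emph{variational problem with parameters $(r,R,L)$} for $m\times n$ matrices consists of
\begin{enumerate}[(a)]
\item a measurable space $\Omega$ with a finite non-zero measure $\mu$,
\item a measurable map $\X:\Omega\to\R^{n\times r}$ with $\|\X(\sigma)\|\le R\sqrt n$ for all $\sigma$,
\item a measurable function $\Psi:\Omega\times\R^{m\times r}\to\R$ such that $\Psi(\cdot,0)$ is bounded and
\[|\Psi(\sigma,\Z)-\Psi(\sigma,\Z')|\le L\|\Z-\Z'\|/\sqrt n.\]
\end{enumerate}
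Its \emph{ground state value} and \emph{free energy} at $\M\in\R^{m\times n}$ are
\[\cM(\M)=\sup_{\sigma\in\Omega}\Psi(\sigma,\M\X(\sigma)),\qquad
\cF(\M)=\frac1n\log\int e^{n\Psi(\sigma,\M\X(\sigma))}\mu(d\sigma).\]
\end{definition}

The problem may depend arbitrarily on $n$ and on the $\bH_j$. Random problems independent of the signs are covered by conditioning. For matrices of bounded operator norm, it is enough that $\Psi$ be Lipschitz on a ball containing all $\M\X(\sigma)$, since we may compose it with the projection onto this ball.

Throughout, $\Phi$ stands for either $\cM$ or $\cF$, and $\sup_{(r,R,L)}$ is the supremum over all problems with these fixed parameters. The following is our main result.

\begin{theorem}\label{thm:main}
Let $\bO$ be an iterated flat transform of depth $k=k(n)$, where $k/\log^*n\to\infty$, and let $\U\sim\Haar(\OO(n))$. Then as $n\to\infty$,
\[\sup_{(r,R,L)}\E\big|\Phi(\bO)-\E\,\Phi(\U)\big|\to0.\]
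The same holds with $\bO$ replaced by $\bO^\top$ or by $\U$.
\end{theorem}

Equivalently, depth $C\log^*n$ achieves error $\eps$ for all large $n$, with $C$ independent of $n$ and of the problem. Some growth of the depth is necessary.

\begin{proposition}\label{prop:necessary}
For each fixed $k$ and all $n$, there is a problem with parameters $(1,1,1)$ such that $\Phi(\bO)=0$ surely, while $\Phi(\U)\le-2^{-k-1}$ with probability tending to 1.
\end{proposition}

State evolution describes the joint empirical law of $(\X,\bO\X)$ when $\X$ is produced by an algorithm. The next corollary compares the sets of all such laws, which are the profiles of the theory of action convergence \cite{BS22}. Let
\[\cS_r(\M)=\{\emp(\X,\M\X):\X\in\R^{n\times r},\ \|\X\|\le\sqrt n\}.\]

\begin{corollary}\label{cor:profile}
In the setting of Theorem \ref{thm:main}, for each fixed $r$, the Hausdorff distance between $\cS_r(\bO)$ and $\cS_r(\U)$ in the Wasserstein-1 metric tends to 0 in probability.
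\end{corollary}

We turn to symmetric matrices. The GOE is normalized to have limiting spectrum $[-2,2]$.

\begin{theorem}\label{thm:sym}
Let $\bO$ and $\U$ be as in Theorem \ref{thm:main}. Let $\bLambda$ be a deterministic diagonal matrix with $\|\bLambda\|_\op\le C_0$ for a constant $C_0$, and set $\W=\bO^\top\bLambda\bO$. Then
\[\sup_{(r,R,L)}\E\big|\Phi(\W)-\E\,\Phi(\U^\top\bLambda\U)\big|\to0.\]
If the entries of $\bLambda$ are the $n$ quantiles of the semicircle law, then $\U^\top\bLambda\U$ may be replaced by $\G\sim\GOE(n)$.
\end{theorem}

\subsection{A Ward identity and strategy of proof}\label{sec:strategy}

We first reduce to the following special problems.

\begin{definition}
A \emph{bilinear model with parameters $(r,R)$} consists of a finite non-zero measure $\mu$ on $\Omega$ and measurable maps $\X,\Y:\Omega\to\R^{n\times r}$ with $\|\X\|,\|\Y\|\le R\sqrt n$. Its free energy is
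\[f(\M)=\frac1n\log\int e^{\Y(\sigma)\cdot\M\X(\sigma)}\mu(d\sigma).\]
\end{definition}

\begin{proposition}\label{prop:bilinear}
In the setting of Theorem \ref{thm:main}, $\E|f(\bO)-\E f(\U)|\to0$ and $\E|f(\U)-\E f(\U)|\to0$, uniformly over bilinear models with fixed parameters $(r,R)$.
\end{proposition}

It suffices to prove this for $k\le\log n$. Indeed, for larger $k$ we may condition on the first $k-\lfloor\log n\rfloor$ layers and absorb them into $\X$, which does not change $\E f(\U)$.

The proof rests on three lemmas. For $t\geq1$, define
\[N_t(\A)=\max\{\y^\top\A\x:\ \x,\y\text{ are }(n/t)\text{-sparse},\ \|\x\|,\|\y\|\le1\},\]
so that $N_t(\A)=0$ when $t>n$.

\begin{lemma}\label{lem:uncertainty}
There are constants $t_0,C$ depending only on $K$ such that the following holds for all large $n$. Let $t\geq t_0$ and $k\geq2\log^*n+1$, let $\bH_0,\ldots,\bH_k$ be flat, and let $\A=\bH_k\D_k\cdots\bH_1\D_1\bH_0$. Then $N_t(\A)\le Ct^{-1/10}$ with probability at least $1-1/n$.
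\end{lemma}

Write $\bO_j=\bH_j\D_j\cdots\bH_1\D_1$ for the partial products, with $\bO_0=\mathbf I$. We measure the non-Gaussianity of $\bXi\in\R^{n\times p}$ by
\[\Delta(\bXi)=\BL\big(\emp(\bXi),\ \cN(0,\bXi^\top\bXi/n)\big).\]

\begin{lemma}\label{lem:gaussian}
Suppose $k/\log^*n\to\infty$ and $k\le\log n$. For any fixed $p$ and $R$,
\[\E\bigg[\sup_{\bXi\in\R^{n\times p}:\,\|\bXi\|\le R\sqrt n}\ \frac1k\sum_{j=0}^{k-1}\Delta(\bO_j\bXi)\bigg]\to0.\]
\end{lemma}

Because the supremum is inside the expectation, this lemma applies to samples from any Gibbs measure defined by $\bO$. Now let $\mathbf E_{ii'}=\mathbf e_i\mathbf e_{i'}^\top-\mathbf e_{i'}\mathbf e_i^\top$, and define for smooth $g:\OO(n)\to\R$
\begin{equation}\label{eq:laplacian}
\cL g(\M)=\frac1n\sum_{i<i'}\frac{d^2}{d\theta^2}\,g\big(\M e^{\theta\mathbf E_{ii'}}\big)\Big|_{\theta=0}.
\end{equation}
This is a multiple of the Laplacian of the group. It is unchanged if every $\mathbf E_{ii'}$ is conjugated by a common orthogonal matrix. Haar measure satisfies the Ward identity $\E\,\cL g(\U)=0$ for all $g$. We show that $\bO$ nearly satisfies it whenever $g$ is a function of a free energy.

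\begin{lemma}\label{lem:ward}
Suppose $k/\log^*n\to\infty$ and $k\le\log n$. Then $\E\,\cL(\varphi\circ f)(\bO)\to0$, uniformly over bilinear models with fixed parameters $(r,R)$ and over smooth $\varphi:\R\to\R$ with $|\varphi'|,|\varphi''|$ bounded by a fixed constant.
\end{lemma}

The reason is the following. Reflecting one coordinate at layer $j$ preserves the law of $\bO$, because the reflection is absorbed by $\D_{j+1}$. When the replicas have Gaussian empirical law at that layer, reflection along any other direction in a coordinate plane has nearly the same average effect on the free energy. A product of two such reflections is a rotation.

The class of bilinear models is preserved by $\X\mapsto\B\X$ for orthogonal $\B$. So Lemma \ref{lem:ward} applies along the entire path $\bO\B_\tau$, where $\B_\tau$ is Brownian motion on $\SO(n)$. For a large constant $\tau$, this matrix is close in operator norm to a Haar matrix, and Proposition \ref{prop:bilinear} follows.

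\subsection{Universality for rectangular matrices}

\begin{theorem}\label{thm:rect}
Let $m/n\to\gamma\in(0,\infty)$. Let $\bO'\in\OO(m)$ and $\bO\in\OO(n)$ be independent iterated flat transforms whose depths satisfy $k/\log^*n\to\infty$, and let $\U',\U$ be independent Haar matrices of the same sizes. Let $\bLambda\in\R^{m\times n}$ be deterministic and diagonal with $\|\bLambda\|_\op\le C_0$, and set $\A=\bO'\bLambda\bO$. Then
\[\sup_{(r,R,L)}\E\big|\Phi(\A)-\E\,\Phi(\U'\bLambda\U)\big|\to0.\]
Let $\G\in\R^{m\times n}$ have i.i.d.\ $\cN(0,1/n)$ entries. If the entries of $\bLambda$ are the $\min(m,n)$ quantiles of the limiting (Marchenko--Pastur) singular value law of $\G$, then $\U'\bLambda\U$ may be replaced by $\G$.
\end{theorem}

\subsection{Applications}

\begin{example}[Spin glasses]
Take $\Omega=\{\pm1\}^n$ with counting measure, $\X(\x)=\x$, and $\Psi(\x,\mathbf z)=(\beta\,\x^\top\mathbf z/2+h\,\x^\top\mathbf 1)/n$. Let $\W=\bO^\top\bLambda\bO$ with semicircular $\bLambda$. By Theorem \ref{thm:sym}, for all $\beta$ and $h$,
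\[\frac1n\log\sum_{\x\in\{\pm1\}^n}\exp\Big(\frac\beta2\,\x^\top\W\x+h\,\x^\top\mathbf1\Big)\]
has the same limit as for the Sherrington--Kirkpatrick model, which is given by the Parisi formula \cite{Gue03,Tal06}. The ground state energies also agree, in contrast to the example in the introduction.

For any other bounded spectrum, the free energy agrees up to $o(1)$ with that of the orthogonally invariant model at every temperature. This includes the random orthogonal model of \cite{MPR94}. Vector spins, bipartite models, and arbitrary constraints on the spins are obtained by changing $\Omega$, $\X$, and $\Psi$.
\end{example}

\begin{example}[Uniform compressed sensing]
Let $\gamma<1$, and let $\A$ be as in Theorem \ref{thm:rect} with Marchenko--Pastur singular values. Let $T$ be any set of unit vectors. Taking $\Psi=\pm\|\mathbf z\|/\sqrt n$ and $\Omega=\sqrt n\,T$ shows that the minimum and maximum of $\|\A\x\|$ over $T$ are within $o_\PP(1)$ of their expectations for $\G$. When $T$ consists of the $s$-sparse unit vectors, this says that $\A$ has the Gaussian restricted isometry constants. For general $T$ with Gaussian width $w(T)$, Gordon's inequality \cite{Gor88} gives
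\[\inf_{\x\in T}\|\A\x\|\geq\frac{\sqrt m-w(T)}{\sqrt n}-o_\PP(1).\]

The strong threshold of basis pursuit transfers as well. Let $\tau_s(\x)$ be the $\ell_1$ norm of $\x$ after its $s$ largest entries in absolute value are removed, and set
\[g_s(\A)=\max\big\{(\|\x\|_1-2\tau_s(\x))/n:\ \x\in\ker\A,\ \|\x\|=\sqrt n\big\}.\]
Basis pursuit recovers all $s$-sparse vectors if and only if $g_s(\A)<0$ \cite[Chapter 4]{FR13}. The kernel of $\A$ is the image of a fixed coordinate subspace under $\bO^\top$, and that of $\G$ is distributed as its image under $\U$. Hence Theorem \ref{thm:main} shows that $g_s(\A)$ and $g_s(\G)$ concentrate around the same number.

Fix $\eps>0$ and let $d=\lceil\eps n\rceil$. Then $\tau_{s+d}\le(1-\eps)\tau_s$ for every $s$. By Kashin's theorem \cite{Kas77}, with probability tending to 1, all $\x\in\ker\G$ satisfy $\|\x\|_1\geq c\sqrt n\|\x\|$. On this event,
\[g_s(\G)<0\ \Rightarrow\ g_{s-d}(\G)\le-c\eps,\qquad g_s(\G)\geq0\ \Rightarrow\ g_{s+d}(\G)\geq c\eps.\]
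So if $\G$ recovers all $s$-sparse vectors with high probability, then $\A$ recovers all $(s-d)$-sparse vectors with high probability. If $\G$ fails at $s$ with high probability, then $\A$ fails at $s+d$. In particular, Donoho's strong neighborliness bound \cite{Don06} holds for $\A$.
\end{example}

\begin{example}[Non-convex learning]
Let $\x_*$ be a ground truth, let $\Theta$ be any parameter set, and suppose both lie in the ball of radius $R\sqrt n$. For any Lipschitz loss $\ell$ and bounded penalty $\rho$, Theorem \ref{thm:rect} with $\X=(\x,\x_*)$ applies to
\[\inf_{\x\in\Theta}\ \frac1n\sum_{\alpha=1}^m\ell\big((\A\x)[\alpha],(\A\x_*)[\alpha]\big)+\rho(\x).\]
This covers the optimal hinge loss of the binary perceptron and the optimal training loss of phase retrieval with an amplitude loss. Larger $r$ covers networks with a fixed number of hidden units. No delocalization of the minimizer is assumed.
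\end{example}

\section{Proofs}

We use Talagrand's inequality \cite{Tal95}: if $\xi$ is uniform on $\{\pm1\}^n$ and $g$ is convex and $\lambda$-Lipschitz on $[-1,1]^n$, then
\begin{equation}\label{eq:talagrand}
\PP\big[|g(\xi)-\E g(\xi)|>u\big]\le Ce^{-cu^2/\lambda^2}.
\end{equation}

\subsection{The uncertainty principle}

In this section we prove Lemma \ref{lem:uncertainty}. Constants depend only on $K$, and $t_0$ is taken sufficiently large. Fix $t\in[t_0,n]$ and set
\[s=n/t,\qquad m_*=\lfloor t^{1/10}\rfloor,\qquad \theta_m=2^m/\sqrt n.\]
Let $\cS$ be the set of $s$-sparse unit vectors. Let $c_m(z)=\max(-\theta_m,\min(z,\theta_m))$, applied entrywise to vectors. We first show that the clipped part of the transform of any sparse vector is spread out by one more layer.

\begin{lemma}\label{lem:clip}
Let $\bH,\bH'$ be flat and let $\D$ be a random sign matrix. For large $n$, with probability at least $1-n^{-3}$, every $\x\in\cS$ admits a decomposition
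\[\bH'\D\,c_{m_*}(\bH\x)=\mathbf g(\x)+\mathbf r(\x),\qquad\|\mathbf g(\x)\|_\infty\le\frac{2t^{3/10}}{\sqrt n},\qquad\|\mathbf r(\x)\|\le Ct^{-1/10}.\]
\end{lemma}

\begin{proof}
Let $\delta=t^{-1/5}$. Write $c_{m_*}=\sum_{m=0}^{m_*}\phi_m$, where $\phi_0=c_0$ and $\phi_m=c_m-c_{m-1}$. Each $\phi_m$ is 1-Lipschitz, vanishes at 0, and is bounded by $\theta_m$. For $m\geq1$ it vanishes on $[-\theta_m/2,\theta_m/2]$. Since $\|\x\|_1\le\sqrt s$, we have $\|\bH\x\|_\infty\le K\sqrt{s/n}$. So $\phi_m(\bH\x)=0$ unless $4^m\le4K^2s$, and we consider only such $m\le m_*$.

\emph{Step 1: a small approximating family.} Let $M=\lceil K^2s/(\delta^24^m)\rceil$. The quantity being rounded is at least $1/(4\delta^2)\geq1$, so $M\le2K^2nt^{-3/5}4^{-m}$. Each $\x\in\cS$ is the mean of a random vector with values in $\{0,\pm\sqrt s\,\mathbf e_1,\ldots,\pm\sqrt s\,\mathbf e_n\}$. Let $\hat\x$ be the average of $M$ independent copies of this vector. Each entry of $\bH(\hat\x-\x)$ has variance at most $K^2s/(nM)\le\delta^2\theta_m^2$. By Hoeffding's inequality, it exceeds $\theta_m/4$ in absolute value with probability at most $2e^{-1/(32\delta^2)}$.

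For $m=0$, this gives $\E\|\phi_0(\bH\hat\x)-\phi_0(\bH\x)\|^2\le n\delta^2\theta_0^2=\delta^2$. For $m\geq1$, at most $16/\theta_m^2$ entries of $\bH\x$ exceed $\theta_m/4$ in absolute value. At any other entry, the two values of $\phi_m$ are both 0 unless the approximation error exceeds $\theta_m/4$. Therefore
\[\E\|\phi_m(\bH\hat\x)-\phi_m(\bH\x)\|^2\le16\delta^2+2\cdot4^me^{-t^{2/5}/32}\le17\delta^2,\]
using $m\le t^{1/10}$ and $t\geq t_0$.

Let $\cP_m$ be the set of all possible vectors $\p=\phi_m(\bH\hat\x)$ that have $\|\p\|\le2$. We have shown that every $\phi_m(\bH\x)$ is within distance $5\delta$ of $\cP_m$. Each $\p\in\cP_m$ has $\|\p\|_\infty\le\theta_m$. Counting multisets, and using $n/M\le t4^m$,
\begin{equation}\label{eq:entropy}
\log|\cP_m|\le\log\binom{2n+M}{M}\le M\log\big(e(2t4^m+1)\big)\le Cnt^{-1/2}4^{-m}.
\end{equation}

\emph{Step 2: a union bound.} Fix $\p\in\cP_m$ and write $\D=\diag(\xi)$. Let $\rho(\xi)$ be the Euclidean distance from $\mathbf z=\bH'\diag(\p)\xi$ to the cube $[-b,b]^n$, where $b=1/(\delta\sqrt n)$. This function is convex and $\theta_m$-Lipschitz. Moreover,
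\[\E\rho^2\le b^{-2}\sum_{i=1}^n\E\,z[i]^4\le\delta^2n\cdot n\cdot3(4K^2/n)^2=48K^4\delta^2.\]
By \eqref{eq:talagrand}, we have $\rho\le(7K^2+1)\delta$ outside an event of probability $C\exp(-cnt^{-2/5}4^{-m})$. For $t\geq t_0$ this exponent dominates \eqref{eq:entropy}. So the bound on $\rho$ holds for all $\p\in\cP_m$ outside an event of the same probability, with $c$ halved.

If $t^{1/10}\le(\log n)/4$, then $nt^{-2/5}4^{-m}\geq\sqrt n$ for large $n$. Otherwise, $4^m\le4K^2n/t$ gives $nt^{-2/5}4^{-m}\geq t^{3/5}/(4K^2)\geq c\log^6n$. There are $O(\log n)$ values of $m$, so the total failure probability is at most $n^{-3}$.

On the remaining event, each $\bH'\D\phi_m(\bH\x)$ is within distance $C\delta$ of $[-b,b]^n$. Summing over at most $2t^{1/10}$ values of $m$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:uncertainty}]
The case $t>n$ is trivial. For $k\geq3$, write
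\[\A=\bH_k\D_k\A^-\D_1\bH_0,\qquad\A^-=\bH_{k-1}\D_{k-1}\cdots\D_2\bH_1.\]
We claim that, with probability at least $1-n^{-2}$,
\begin{equation}\label{eq:recursion}
N_t(\A)\le N_{t'}(\A^-)+Ct^{-1/10},\qquad t'=4^{\lfloor t^{1/10}\rfloor}.
\end{equation}
Let $\cS_0\subset\cS$ be a $(1/t)$-net with $\log|\cS_0|\le Cn(\log t)/t$. Since $\A$ is orthogonal, $N_t(\A)\le\max_{\x,\y\in\cS_0}\y^\top\A\x+2/t$. Decompose
\[\bH_0\x=\mathbf l+\mathbf h,\quad\mathbf l=c_{m_*}(\bH_0\x),\qquad\bH_k^\top\y=\mathbf l'+\mathbf h',\quad\mathbf l'=c_{m_*}(\bH_k^\top\y).\]
The vectors $\mathbf h,\mathbf h'$ are $(n/t')$-sparse and have norm at most 1. We have
\[\y^\top\A\x=\y^\top\bH_k\D_k\A^-\D_1\mathbf l+\mathbf l'^\top\D_k\A^-\D_1\mathbf h+\mathbf h'^\top\D_k\A^-\D_1\mathbf h,\]
and the last term is at most $N_{t'}(\A^-)$.

The first term equals $\v^\top\D_2\,\bH_1\D_1\mathbf l$, for a unit vector $\v$ that depends only on $\y$ and $\D_3,\ldots,\D_k$. On the event of Lemma \ref{lem:clip}, $\bH_1\D_1\mathbf l=\mathbf g(\x)+\mathbf r(\x)$, where the decomposition depends only on $\x$ and $\D_1$. The vector $\mathbf r(\x)$ contributes at most $Ct^{-1/10}$. Conditionally on all sign matrices except $\D_2$, Hoeffding's inequality gives
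\[\PP\big[|\v^\top\D_2\mathbf g(\x)|>t^{-1/10}\big]\le2\exp(-nt^{-4/5}/8).\]
For $t\geq t_0$, a union bound over $\x,\y\in\cS_0$ leaves a failure probability of at most $2\exp(-nt^{-4/5}/16)\le2\exp(-n^{1/5}/16)$. The second term is bounded in the same way after transposition, with $\D_k,\D_{k-1}$ in place of $\D_1,\D_2$. This proves \eqref{eq:recursion}.

Now iterate \eqref{eq:recursion}, removing two sign matrices at each step. Let $t^{(0)}=t$, $t^{(j+1)}=(t^{(j)})'$, and $u_j=(t^{(j)})^{1/20}$. For large $t_0$ we have $u_{j+1}\geq e^{u_j}$. Thus $t^{(j)}>n$ after at most $\log^*n$ steps, and then $N_{t^{(j)}}=0$. The condition $k\geq2\log^*n+1$ ensures that at least three sign matrices remain at each step. The errors sum to $C\sum_ju_j^{-2}\le2Ct^{-1/10}$, and the failure probability is at most $n^{-2}\log^*n$.
\end{proof}

\subsection{Gaussianity at most layers}

We now prove Lemma \ref{lem:gaussian}. Coupling rows with rows, and coupling the two Gaussian laws as $\bXi^\top\mathbf g/\sqrt n$ and $\bXi'^\top\mathbf g/\sqrt n$ for $\mathbf g\sim\cN(0,\mathbf I)$, we have
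\begin{equation}\label{eq:deltalip}
|\Delta(\bXi)-\Delta(\bXi')|\le2\|\bXi-\bXi'\|/\sqrt n.
\end{equation}

\begin{lemma}\label{lem:onelayer}
Fix $p,b,\eps>0$. There is $c>0$ such that for large $n$, any flat $\bH$, and any deterministic $\bXi\in\R^{n\times p}$ whose rows have norm at most $b$, we have $\PP[\Delta(\bH\D\bXi)>\eps]\le e^{-cn}$.
\end{lemma}

\begin{proof}
The laws on $\R^p$ with second moment at most $b^2$ form a compact set under $\BL$, and characteristic functions separate them. So there are $\eps'>0$ and finitely many $\mathbf u\in\R^p$ such that two laws in this set are within distance $\eps$ whenever their characteristic functions differ by at most $\eps'$ at these points. Fix one such $\mathbf u$ and let $\v=\bXi\mathbf u$, so that $\|\v\|_\infty\le C$. It suffices to show that
\[g(\xi)=\frac1n\sum_{a=1}^n\exp\big(\sqrt{-1}\,(\bH\diag(\v)\xi)[a]\big)\]
is within $\eps'$ of $e^{-\|\v\|^2/2n}$ outside an event of exponentially small probability.

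Let $\sigma_a^2=\sum_iH[a,i]^2v[i]^2$. Then
\[\E g=\frac1n\sum_a\prod_i\cos(H[a,i]v[i])=\frac1n\sum_ae^{-\sigma_a^2/2}+O(1/n).\]
By flatness, $n^{-1}\sum_a(\sigma_a^2-\|\v\|^2/n)^2\le\kappa_n^2\|\v\|_\infty^4\to0$. Hence $\E g=e^{-\|\v\|^2/2n}+o(1)$.

The real and imaginary parts of $g$ have Hessians bounded below by $-n^{-1}\diag(\v)^2$. They become convex after adding $\|\diag(\v)\xi\|^2/2n$, which is constant on $\{\pm1\}^n$. The resulting functions are $(C/\sqrt n)$-Lipschitz on $[-1,1]^n$, so \eqref{eq:talagrand} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gaussian}]
Fix $\eps\in(0,R)$. Choose a constant $t\geq t_0$ so large that the bound $\eta=Ct^{-1/10}$ of Lemma \ref{lem:uncertainty} satisfies $2R^2\eta\le\eps^2$. Let $k_0=2\log^*n+1$. For $j'-j>k_0$, the matrix $\bO_{j'}\bO_j^\top$ has the form in Lemma \ref{lem:uncertainty}, up to a sign matrix on the right. Since $k\le\log n$, with probability tending to 1 we have $N_t(\bO_{j'}\bO_j^\top)\le\eta$ for all $|j-j'|>k_0$.

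On this event, let $\mathbf P_0,\ldots,\mathbf P_{k-1}$ be any coordinate projections of rank at most $n/t$, and let $\V_j=\mathbf P_j\bO_j$. The Schur test applied to the block matrix $(\V_j\V_{j'}^\top)_{j,j'}$ gives
\begin{equation}\label{eq:schur}
\Big\|\sum_j\V_j^\top\V_j\Big\|_\op\le\max_j\sum_{j'}\|\V_j\V_{j'}^\top\|_\op\le2k_0+1+k\eta\le2k\eta
\end{equation}
for large $n$. Given $\bXi$ with $\|\bXi\|\le R\sqrt n$, let $\bXi_j$ be obtained from $\bO_j\bXi$ by setting to zero all rows of norm greater than $R\sqrt t$. There are at most $n/t$ such rows. So \eqref{eq:schur} implies, simultaneously for all such $\bXi$,
\begin{equation}\label{eq:spiky}
\frac1k\sum_{j=0}^{k-1}\|\bO_j\bXi-\bXi_j\|^2\le2\eta R^2n\le\eps^2n.
\end{equation}

Next fix $\bXi$, and call $j$ bad if $\Delta(\bH_{j+1}\D_{j+1}\bXi_j)>\eps$. The matrix $\bXi_j$ is determined by $\D_1,\ldots,\D_j$. By Lemma \ref{lem:onelayer}, $j$ is bad with conditional probability at most $e^{-cn}$ given these matrices. So more than $\eps k$ indices are bad with probability at most $2^ke^{-c\eps kn}$. The ball $\|\bXi\|\le R\sqrt n$ has an $\eps\sqrt n$-net of size at most $(3R/\eps)^{np}$. Since $k\to\infty$, with probability tending to 1 no point of this net has more than $\eps k$ bad indices.

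For each point of the net, \eqref{eq:deltalip}, \eqref{eq:spiky}, and $\Delta\le2$ now give
\[\frac1k\sum_{j=0}^{k-1}\Delta(\bO_{j+1}\bXi)\le\eps+2\eps+2\eps.\]
Passing from the net to the ball adds $2\eps$, and shifting the index adds $2/k$. Since $\eps$ is arbitrary and $\Delta$ is bounded, the lemma follows.
\end{proof}

\subsection{The Ward identity}

In this section we prove Lemma \ref{lem:ward}. Constants depend only on $r$, $R$, and the bounds for $\varphi',\varphi''$. All error terms are uniform over the model and over $\varphi$. We write $f=f(\bO)$, and $\langle\cdot\rangle$ for the average under the Gibbs measure proportional to $e^{\Y\cdot\bO\X}\mu$.

A \emph{field} is a map $\sigma\mapsto(z(\sigma),w(\sigma))\in\R^{2\times r}\times\R^{2\times r}$. Denote the rows by $z_1,z_2,w_1,w_2$, and set
\[a=w_1\cdot z_2-w_2\cdot z_1,\qquad b=w_1\cdot z_1+w_2\cdot z_2,\qquad N=\|z\|^2+\|w\|^2,\]
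\[\cW=\langle a^2\rangle-\langle a\rangle^2-\langle b\rangle,\qquad Q_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix},\qquad S=\begin{pmatrix}-1&0\\0&1\end{pmatrix}.\]
Then $|a|,|b|\le N/2$ and $w\cdot Q_\theta z=b\cos\theta+a\sin\theta$. We use two random fields.
\begin{itemize}
\item The \emph{coordinate field}. Choose $(j,i,i')$ uniformly from $\{0,\ldots,k-1\}\times[n]^2$. Let $z$ consist of rows $i,i'$ of $\bO_j\X$, and let $w$ consist of rows $i,i'$ of $\bO_j\bO^\top\Y$. We write $\E$ for the expectation over $\bO$ and $(j,i,i')$.
\item The \emph{Gaussian field}. Let $\bGamma\in\R^{2\times n}$ have i.i.d.\ $\cN(0,1/n)$ entries, and set $z=\bGamma\X$ and $w=\bGamma\bO^\top\Y$. We write $\tE$ for the expectation over $\bO$ and $\bGamma$.
\end{itemize}
Consider replicas $\sigma^1,\ldots,\sigma^p$, and let $\bXi\in\R^{n\times2rp}$ collect the matrices $\X(\sigma^l)$ and $\bO^\top\Y(\sigma^l)$. Given $\bO$, $j$, and the replicas, the two rows of the coordinate field at these replicas are independent draws from $\emp(\bO_j\bXi)$. For the Gaussian field they are independent draws from $\cN(0,\bXi^\top\bXi/n)$. These two laws have the same second moments.

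\emph{Step 1: the Laplacian.} For each $j$, compute \eqref{eq:laplacian} with $\mathbf E_{ii'}$ replaced by $\bO_j^\top\mathbf E_{ii'}\bO_j$. The rotation by $\theta$ changes the exponent $\Y\cdot\bO\X$ by $b(\cos\theta-1)+a\sin\theta$, for the coordinate field at $(j,i,i')$. The first two derivatives of $nf$ at $\theta=0$ are therefore $\langle a\rangle$ and $\cW$. We have $\sum_{i,i'}a^2\le4R^4n^2$, and the sum of $\cW$ over $i=i'$ is $-2\langle\Y\cdot\bO\X\rangle=O(n)$. It follows that
\begin{equation}\label{eq:step1}
\E\,\cL(\varphi\circ f)(\bO)=\tfrac12\E[\varphi'(f)\cW]+O(1/n)=\tfrac12\tE[\varphi'(f)\cW]+O(1/n).
\end{equation}
The second equality holds because, written with two replicas, each monomial of $\cW$ has degree 0 or 2 in each row. So its expectation depends only on second moments.

\emph{Step 2: comparison of the two fields.} Let $h$ be a fixed bounded Lipschitz vector-valued function of $(z,w)$. Let $F$ be a fixed continuous function on the closed convex hull of its range. We claim that, uniformly over functions $\zeta$ of $\bO$ with $|\zeta|\le1$,
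\begin{equation}\label{eq:compare}
\E[\zeta\,F(\langle h\rangle)]-\tE[\zeta\,F(\langle h\rangle)]\to0.
\end{equation}
By the Stone--Weierstrass theorem, we may assume that $F$ is a monomial of some degree $p$. Then $F(\langle h\rangle)$ is the Gibbs average over $p$ replicas of a bounded Lipschitz function of the two rows. So the difference in \eqref{eq:compare} is at most
\[C_{h,F}\cdot\E\Big\langle\frac1k\sum_{j=0}^{k-1}\Delta(\bO_j\bXi)\Big\rangle.\]
Since $\|\bXi\|\le R\sqrt{2pn}$, this tends to 0 by Lemma \ref{lem:gaussian}.

\emph{Step 3: reflections of the Gaussian field.} Fix $T\geq1$. Let $\chi\in[0,1]$ be a Lipschitz function of $N$ that equals 1 for $N\le T$ and 0 for $N\geq2T$. Let $\omega:[0,1]\to[0,1]$ be continuous, equal to 0 on $[0,1/4]$ and to 1 on $[1/2,1]$, and set $u=\omega(\langle\chi\rangle)$. Let $\cW_\chi$ be defined as $\cW$, with $\langle\cdot\rangle$ replaced by $\langle\chi\,\cdot\rangle/\langle\chi\rangle$, and with $\cW_\chi=0$ if $\langle\chi\rangle=0$. Then $|\cW_\chi|\le CT^2$. Entries of the Gaussian field have variance at most $R^2$, so
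\begin{equation}\label{eq:tails}
\tE\langle N^4\rangle\le C,\qquad\tE\langle1-\chi\rangle\le CT^{-3}.
\end{equation}

On the event $u>0$, define
\[g(\theta)=\log\big\langle\chi\exp(w\cdot SQ_\theta z-w\cdot z)\big\rangle,\]
and interpret products of $u$ with $g$ or its derivatives as 0 elsewhere. The function $g$ and its first two derivatives are bounded in terms of $T$. Given $\bO$, the law of the Gaussian field is invariant under $(z,w)\mapsto(Q_\alpha z,Q_\alpha w)$. This map fixes $\chi$, $u$, and $w\cdot z$. It sends $g(\theta)$ to $g(\theta+2\alpha)$, because $Q_{-\alpha}S=SQ_\alpha$. Thus $\tE[\varphi'(f)\,u\,g(\theta)]$ does not depend on $\theta$, and $\tE[\varphi'(f)\,u\,g''(0)]=0$.

The product $u\,g''(0)$ has the form $F(\langle h\rangle)$ of Step 2. Indeed, it is a function of finitely many Gibbs averages of compactly supported Lipschitz functions. It is continuous because its denominator $e^{g(0)}$ is at least $e^{-2T}\langle\chi\rangle$, and $u=0$ when $\langle\chi\rangle\le1/4$. So for the coordinate field, as $n\to\infty$ with $T$ fixed,
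\begin{equation}\label{eq:step3}
\E[\varphi'(f)\,u\,g''(0)]=o(1).
\end{equation}

\emph{Step 4: the sign flip.} Let $\bO^*$ be obtained from $\bO$ by negating $D_{j+1}[i,i]$. A star will denote any quantity computed for $\bO^*$ with the same $(j,i,i')$. The flip is an involution that preserves the joint law of the signs and $(j,i,i')$.

Suppose $i\ne i'$. The opposite case has probability $1/n$ and contributes $o(1)$ below. The matrix $\bO_j$ does not involve $\D_{j+1}$, and $\bO_j\bO^\top=\D_{j+1}\bH_{j+1}^\top\cdots\D_k\bH_k^\top$. Hence
\[z^*=z,\qquad w^*=Sw,\qquad\chi^*=\chi,\qquad\Y\cdot\bO^*\X=\Y\cdot\bO\X+w\cdot Sz-w\cdot z.\]
Consequently $g(\theta)=\log\langle\chi\exp(w^*\cdot Q_\theta z^*-w^*\cdot z^*)\rangle^*+\text{const}$, and $g''(0)=\cW_\chi^*$ whenever $u>0$. Applying the involution to \eqref{eq:step3}, we obtain
\begin{equation}\label{eq:flipped}
\E[\varphi'(f^*)\,u^*\,\cW_\chi]=o(1).
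\end{equation}

By Markov's inequality, \eqref{eq:compare}, and \eqref{eq:tails}, we have $\PP[\langle\chi\rangle<1/2]\le CT^{-3}+o(1)$. The same bound holds for $\langle\chi\rangle^*$. When both averages are at least $1/2$, we have $u=u^*=1$ and
\[e^{n(f^*-f)}=\langle e^{w\cdot Sz-w\cdot z}\rangle\geq e^{-2T}/2.\]
By symmetry, $|f^*-f|\le(2T+1)/n$ on this event. Since $|\cW_\chi|\le CT^2$, we may remove the stars in \eqref{eq:flipped} at a cost of $C/T+o(1)$. Applying \eqref{eq:compare} to $u\cW_\chi$ then gives
\begin{equation}\label{eq:step4}
\big|\tE[\varphi'(f)\,u\,\cW_\chi]\big|\le C/T+o(1).
\end{equation}

\emph{Step 5: removing the cutoff.} If $\langle\chi\rangle\geq1/2$, then for any function $q$ the Cauchy--Schwarz inequality gives
\[\Big|\frac{\langle\chi q\rangle}{\langle\chi\rangle}-\langle q\rangle\Big|=\frac{|\langle q(\chi-\langle\chi\rangle)\rangle|}{\langle\chi\rangle}\le2\langle q^2\rangle^{1/2}\langle1-\chi\rangle^{1/2}.\]
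We apply this with $q=a,a^2,b$. If $\langle\chi\rangle<1/2$, we use instead $|u\cW_\chi|+|\cW|\le C(1+\langle N^2\rangle)$ and $\langle1-\chi\rangle>1/2$. In both cases,
\[|u\cW_\chi-\cW|\le C(1+\langle N^4\rangle)^{1/2}\langle1-\chi\rangle^{1/2}.\]
By \eqref{eq:tails}, $\tE|u\cW_\chi-\cW|\le CT^{-3/2}$. Combining this with \eqref{eq:step1} and \eqref{eq:step4} yields $|\E\,\cL(\varphi\circ f)(\bO)|\le C/T+o(1)$. Taking $n\to\infty$ and then $T\to\infty$ proves Lemma \ref{lem:ward}.\qed

\subsection{Interpolation to Haar measure}

\begin{proof}[Proof of Proposition \ref{prop:bilinear}]
The claim for $f(\U)$ is Lemma \ref{lem:concentration}. For $f(\bO)$, assume $k\le\log n$ as in Section \ref{sec:strategy}. Fix $\eps>0$ and set
\[\varphi(x)=\sqrt{\eps^2+(x-\E f(\U))^2},\]
so that $|\varphi'|\le1$ and $|\varphi''|\le1/\eps$. Let $\B_\tau$ be the Brownian motion on $\SO(n)$ with generator $\cL$, started at the identity and independent of $\bO$. For fixed $\B$, the map $\M\mapsto f(\M\B)$ is the free energy of a bilinear model with the same parameters. By conjugation invariance of $\cL$, and Lemma \ref{lem:ward} applied conditionally on $\B_\tau$,
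\[\frac{d}{d\tau}\,\E\,\varphi(f(\bO\B_\tau))=\E\,\cL(\varphi\circ f)(\bO\B_\tau)=o(1)\]
uniformly in $\tau$.

By Lemma \ref{lem:coupling}, there are a constant $\tau$ and a coupling of $\B_\tau$ with $\U_0\sim\Haar(\SO(n))$, independent of $\bO$, such that $\E\|\B_\tau-\U_0\|_\op\le\eps$ for large $n$. The determinant of $\bO$ is a uniform sign, so $\bO\U_0\sim\Haar(\OO(n))$. Since $f$ is $R^2$-Lipschitz in operator norm,
\[\E|f(\bO)-\E f(\U)|\le\E\,\varphi(f(\bO))\le\E\,\varphi(f(\U))+R^2\eps+o(1)\le(1+R^2)\eps+o(1).\]
As $\eps$ is arbitrary, this proves the proposition.
\end{proof}

\subsection{Universality for general variational problems}

\begin{lemma}\label{lem:reduction}
Fix $r,R,L,C_0,\eps$. There are constants $\beta,\lambda,R'>0$ such that the following holds for large $n$. For every problem for $n\times n$ matrices with parameters $(r,R,L)$, there is a finite non-zero measure $\nu$ on pairs $(\X,\Y)$ with $\|\X\|,\|\Y\|\le R'\sqrt n$ such that, for all $\|\M\|_\op\le C_0$,
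\begin{equation}\label{eq:reduction}
\Big|\Phi(\M)-\frac1{\lambda n}\log\int e^{-\beta\|\Y-\M\X\|^2/2}\,d\nu\Big|\le\eps.
\end{equation}
\end{lemma}

\begin{proof}
First let $\Phi=\cF$, and take $\lambda=1$ and $\beta\geq2r$. Let $\nu$ be the image under $(\sigma,\Y)\mapsto(\X(\sigma),\Y)$ of
\[(\beta/2\pi)^{nr/2}\,e^{n\Psi(\sigma,\Y)}\,\mathbf 1\{\|\Y\|\le(C_0R+1)\sqrt n\}\,\mu(d\sigma)\,d\Y.\]
For fixed $\sigma$, the integral over $\Y$ in \eqref{eq:reduction} is the expectation of $e^{n\Psi(\sigma,\Y)}$ times the indicator, where $\Y=\M\X+\bGamma/\sqrt\beta$ and $\bGamma\in\R^{n\times r}$ is standard Gaussian. By Gaussian concentration, its ratio to $e^{n\Psi(\sigma,\M\X)}$ is at most
\[\E\,e^{L\sqrt{n/\beta}\,\|\bGamma\|}\le\exp\big(nL\sqrt{r/\beta}+nL^2/(2\beta)\big).\]
Restricting to the event $\|\bGamma\|\le\sqrt{2nr}$, which has probability at least $1/2$, shows that the ratio is at least $\frac12\exp(-nL\sqrt{2r/\beta})$. This proves \eqref{eq:reduction} for large $\beta$.

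For $\Phi=\cM$, take a $\delta\sqrt n$-net of the ball $\|\X\|\le R\sqrt n$ of size at most $(3R/\delta)^{nr}$. Assign each $\sigma$ to a point of the net nearest to $\X(\sigma)$, and discard points to which no $\sigma$ is assigned. For a remaining point $\X$, let $\Psi_\X(\Z)$ be the supremum of $\Psi(\sigma,\Z)$ over those $\sigma$ assigned to it. This function has the same Lipschitz bound as $\Psi$, and
\[\Big|\cM(\M)-\frac1{\lambda n}\log\sum_\X e^{\lambda n\Psi_\X(\M\X)}\Big|\le LC_0\delta+\frac r\lambda\log\frac{3R}\delta.\]
Choose $\delta$ small and then $\lambda$ large, and apply the first case to the problem with objective $\lambda\Psi_\X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For orthogonal $\M$, the exponent in \eqref{eq:reduction} equals $\beta\Y\cdot\M\X-\beta(\|\X\|^2+\|\Y\|^2)/2$. Absorbing the last term into $\nu$ gives a bilinear model whose parameters do not depend on $n$. Apply Proposition \ref{prop:bilinear} and let $\eps\to0$. For $\bO^\top$, exchange the roles of $\X$ and $\Y$.
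\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
For $\M=\bO^\top\bLambda\bO$, the exponent in \eqref{eq:reduction} equals $-\beta\|\bO\Y-\bLambda\bO\X\|^2/2$. Divided by $n$, this is a function of $\bO(\X,\Y)\in\R^{n\times2r}$ that is $(C/\sqrt n)$-Lipschitz on the relevant ball. So Theorem \ref{thm:main} applies, and we let $\eps\to0$.

A GOE matrix has the law of $\U^\top\bLambda_G\U$, with ordered eigenvalues $\bLambda_G$ independent of $\U$. The semicircle law and the convergence of the extreme eigenvalues \cite{BS10} give $\E\|\bLambda_G-\bLambda\|_\op\to0$. The last claim follows because $\Phi$ is $LR$-Lipschitz in operator norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
Conditionally on $\bO$, apply Theorem \ref{thm:main} to $\bO'$, with $\X$ replaced by $\bLambda\bO\X$. The change of normalization from $n$ to $m$ only alters the parameters by constants. This gives
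\[\E\big|\Phi(\A)-\E_{\U'}\Phi(\U'\bLambda\bO)\big|\to0.\]
Conditionally on $\U'$, apply it to $\bO$ with objective $\Psi(\sigma,\U'\bLambda\Z)$. Averaging over $\U'$ gives
\[\E\big|\E_{\U'}\Phi(\U'\bLambda\bO)-\E\,\Phi(\U'\bLambda\U)\big|\to0.\]
Both limits are uniform over problems. The Gaussian case follows as above, from the Marchenko--Pastur law and the convergence of the extreme singular values \cite{BS10}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:profile}]
Both sets lie in the $W_1$-compact set $\mathcal K$ of laws on $\R^{2r}$ with second moment at most 2. For $\nu\in\mathcal K$, the quantity $-\dist(\nu,\cS_r(\M))$ is the ground state value of $\Psi(\X,\Z)=-W_1(\emp(\X,\Z),\nu)$, which has $L=1$. By Theorem \ref{thm:main}, $\dist(\nu,\cS_r(\bO))-\dist(\nu,\cS_r(\U))\to0$ in probability. The Hausdorff distance is the supremum over $\nu\in\mathcal K$ of the absolute value of this difference. The difference is 2-Lipschitz in $\nu$, so a finite net of $\mathcal K$ suffices.
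\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:necessary}]
Let $T$ be the set of possible values of $\bO\mathbf 1$, so that $|T|\le2^{kn}$. Let $\Omega$ be a single point of mass 1, with $\X=\mathbf 1$ and $\Psi(\mathbf z)=-\dist(\mathbf z,T)/\sqrt n$. Then $\Phi(\bO)=0$. The vector $\U\mathbf 1$ is uniform on the sphere of radius $\sqrt n$, and a cap of Euclidean radius $\delta\sqrt n$ has measure at most $\delta^{n-1}$. For $\delta=2^{-k-1}$, we get $\PP[\Phi(\U)>-\delta]\le2^{kn}\delta^{n-1}\to0$.
\end{proof}

\section{Discussion}

We have shown that a slowly growing number of randomized Hadamard or Fourier transforms reproduces every Lipschitz ground state value and free energy of a Haar matrix. Results at this scale for Gaussian or rotationally invariant matrices therefore transfer to fast transforms, regardless of how they were proved.

A small gap remains between the necessary condition $k\to\infty$ and the sufficient condition $k/\log^*n\to\infty$. The iterated logarithm enters only through Lemma \ref{lem:uncertainty}, and we do not know whether that lemma holds at bounded depth. Our comparison is also qualitative, with additive error $o(1)$ at the scale of $n$. It gives no useful rate in $k$, and it does not address sharp constants at sublinear sparsity. Finally, for a single transform, the examples in the introduction show that universality can hold only in part of the phase diagram. Determining that part, already for the deterministic models of \cite{MPR94}, is outside the scope of this work.

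\appendix
\section{Brownian motion and concentration on the orthogonal group}

Equip $\SO(n)$ with the Hilbert--Schmidt Riemannian metric. It has Ricci curvature $(n-2)/4$ and diameter at most $\pi\sqrt n$ \cite{Mec19}, and $\cL$ is $2/n$ times its Laplace--Beltrami operator. We use two consequences of a lower bound $\varrho>0$ on the Ricci curvature of a compact connected manifold. The heat semigroup at time $s$ contracts the Wasserstein-2 distance by $e^{-\varrho s}$ \cite{vRS05}. Also, by the Lichnerowicz bound on the spectral gap, a $\lambda$-Lipschitz function has variance at most $\lambda^2/\varrho$.

\begin{lemma}\label{lem:coupling}
For every $\eps>0$ there is $\tau>0$ such that, for all large $n$, $\B_\tau$ can be coupled with $\U_0\sim\Haar(\SO(n))$ so that $\E\|\B_\tau-\U_0\|_\op\le\eps$.
\end{lemma}

\begin{proof}
For $n\geq4$, the contraction gives a coupling with $\E\|\B_\tau-\U_0\|^2\le\pi^2ne^{-\tau/2}$. Let $\theta_i$ and $\theta_i'$, for $i\le n/2$, be the rotation angles of the two matrices, taken in $[0,\pi]$ and in increasing order. The Hoffman--Wielandt inequality for the symmetric parts gives
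\[\frac1n\,\E\sum_i(\cos\theta_i-\cos\theta_i')^2\le\pi^2e^{-\tau/2}.\]
The empirical law of the $\theta_i'$ converges in probability to the uniform law on $[0,\pi]$ \cite{Mec19}. So, taking $n\to\infty$ and then $\tau\to\infty$, the same is true of the $\theta_i$. The uniform law has a continuous quantile function and full support on $[0,\pi]$, so weak convergence to it implies uniform convergence of quantile functions. Hence $\E\max_i|\theta_i-\theta_i'|\le\eps$ for a large constant $\tau$ and all large $n$.

The laws of $\B_\tau$ and $\U_0$ are both invariant under conjugation by $\OO(n)$. Form the two block-diagonal rotation matrices with angles $\theta_i$ and $\theta_i'$, and conjugate both by the same independent Haar matrix. This is the required coupling.
\end{proof}

\begin{lemma}\label{lem:concentration}
For a bilinear model with parameters $(r,R)$, we have $\E|f(\U)-\E f(\U)|\le CR^2/\sqrt n$.
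\end{lemma}

\begin{proof}
The function $f$ is $R^2$-Lipschitz, so its variance on each of the two components of $\OO(n)$ is at most $CR^4/n$. It remains to compare the two means. Let $\V$ be Haar-distributed on one component, and let $\v$ be an independent uniform unit vector. Then $\V(\mathbf I-2\v\v^\top)$ is Haar-distributed on the other. By Jensen's inequality for the Gibbs measure at $\V$,
\[\E_\v\,f\big(\V(\mathbf I-2\v\v^\top)\big)-f(\V)\geq-\frac2{n^2}\langle\Y\cdot\V\X\rangle\geq-\frac{2R^2}n.\]
Exchanging the components shows that the two means differ by at most $2R^2/n$.
\end{proof}

\end{document}
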